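\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\E{\mathbb{E}}
\newcommand\Prob{\mathbb{P}}
\newcommand\Var{\operatorname{Var}}
\newcommand\Cov{\operatorname{Cov}}
\newcommand\one{\mathbf{1}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cT{\mathcal{T}}
\newcommand\eps{\varepsilon}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\begin{document}

\title{A Limit Law for the Chromatic Number\\ of Dense Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
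Surya and Warnke conjectured that, when $1-p$ is polynomially small, the fluctuations of $\chi(G(n,p))$ are those of the number of largest independent sets. Yan proved this in the interior of the conjectured range, first when these sets have size $3$, and then when they have any fixed size.

In this paper we allow the size to grow with $n$, far enough to reach every constant $p>1-e^{-2}$. For such $p$, and an explicit set of $n$ of positive lower density, we describe an optimal colouring exactly, determine the variance of $\chi(G(n,p))$ asymptotically, and prove a local Gaussian limit law. On this set the standard deviation is smaller than the Shamir--Spencer bound by a power of $n$. We also settle the remaining boundary case of the Surya--Warnke conjecture.
\end{abstract}

\maketitle

\section{Introduction}

The typical value of the chromatic number of $G(n,p)$ is much better understood than its distribution. For constant $p$, Bollob\'as~\cite{B} showed that with high probability
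\[
\chi(G(n,p))=\big(1+o(1)\big)\frac{n}{2\log_b n},\qquad\text{where } b=\frac1{1-p}.
\]
Heckel~\cite{H18} found the denominator up to an additive $o(1)$, and her formula changes form at $p=1-e^{-2}$. Shamir and Spencer~\cite{SS} proved that the fluctuations are $O(\sqrt n)$, and Alon saved a factor of $\log n$ (see~\cite[Section~7.9]{AS}). For $p<n^{-1/2-\eps}$, by contrast, two values suffice~\cite{AK}.

The first lower bounds for constant $p$ are due to Heckel~\cite{H21}. Building on her work, Heckel and Riordan~\cite{HR} showed that the fluctuations are at least $n^{1/2-o(1)}$ for infinitely many unspecified values of $n$. They also conjectured a Gaussian limit for $p\le 1-e^{-2}$. For $p=1/2$, the Zigzag Conjecture (see~\cite{HR}) predicts that the width oscillates between $n^{1/4+o(1)}$ and $n^{1/2+o(1)}$.

More is known when $q=1-p$ is polynomially small, so that independent sets have bounded size. Let $\mu_t=\binom nt q^{\binom t2}$ be the expected number of independent $t$-sets. Surya and Warnke~\cite[Conjecture~8]{SW} conjectured that if $r\ge1$ is fixed and
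\begin{equation}\label{eq:SW}
n^{-2/r}(\log n)^{1/\binom r2}\ll q\le \big(1+o(1)\big)n^{-2/(r+1)}
\end{equation}
(without the logarithm when $r=1$), then $\chi(G(n,p))$ is concentrated on the scale $\sqrt{\mu_{r+1}}$, and every interval of length $o(\sqrt{\mu_{r+1}})$ has probability $o(1)$. They proved the case $r=1$. Yan~\cite{Y24} treated $r=2$ with $q\ll n^{-2/3}$. He obtained the upper bound, a lower bound along a subsequence for smooth $q(n)$, and a central limit theorem for $q\ll n^{-7/9}$. More recently~\cite{Y26}, he proved a central limit theorem with variance $(1+o(1))\mu_{r+1}/r^2$ for every fixed $r\ge2$, throughout~\eqref{eq:SW} except at the boundary $q=\Theta(n^{-2/(r+1)})$.

Here we let $r$ grow with $n$. For the whole paper, fix a small constant $\eps>0$, let $p=p(n)$ satisfy $1-e^{-2}+\eps\le p<1$, and let $r=r(n)$ be an integer with $2\le r\le\log n$. Limits may be taken along any sequence $n\to\infty$. We write $\chi=\chi(G(n,p))$, denote the standard normal density by $\phi$, and set
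\[
\mu=\mu_{r+1},\qquad \sigma=\frac{\sqrt\mu}{r}\qquad\text{and}\qquad \mu_*=e^r(\log n)^{\frac{r+1}{r-1}}.
\]

\begin{theorem}\label{thm:LLT}
If $\mu_*\ll\mu\ll n/r^2$, then $\Var(\chi)=(1+o(1))\sigma^2$ and
\[
\sum_{k\in\mathbb Z}\bigg|\,\Prob(\chi=k)-\frac1\sigma\,\phi\Big(\frac{k-\E\chi}{\sigma}\Big)\bigg|\longrightarrow0 .
\]
In particular, $(\chi-\E\chi)/\sigma\stackrel{d}{\longrightarrow}\mathcal N(0,1)$.
\end{theorem}

For fixed $r$ the hypothesis is exactly the range of~\cite{Y26}, and the new information is the local form of the limit. The main point, however, is that the theorem also applies when $q=n^{-o(1)}$, and even when $q$ is constant.

\begin{corollary}\label{cor:const}
Let $p\in(1-e^{-2},1)$ be constant, and set $n_t=(t/e)\,b^{(t-1)/2}$. The conclusions of Theorem~\ref{thm:LLT} hold with $r=t-1$ whenever $t\to\infty$ and
\[
(e+\eps)\,n_t\le n\le(\sqrt b-\eps)\,n_t .
\]
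In particular, if $2/\log b<\theta<1$ and $n=\lfloor b^{\theta/2}n_t\rfloor$, then $\Var(\chi)=n^{\theta+o(1)}$.
\end{corollary}

Indeed, for these $n$ Stirling's formula gives $\mu^{1/t}=(1+o(1))n/n_t$, while $\mu_*^{1/t}\to e$ and $(n/r^2)^{1/t}\to\sqrt b$. Since $n_{t+1}/n_t\to\sqrt b$, the corollary covers a positive proportion of each interval $[n_t,n_{t+1}]$; for $p=0.99$ and small $\eps$ this proportion exceeds $80\%$. To our knowledge, neither a limit law for $\chi$ nor a power saving over the Shamir--Spencer bound was previously known for any constant $p$, along any sequence of $n$. For $p>1-e^{-4}$ we may take $\theta<1/2$, so the width falls below the minimum that the Zigzag Conjecture predicts at $p=1/2$.

Our second theorem includes the upper end of the range. For fixed $r\ge2$ it covers all of~\eqref{eq:SW}, and so completes the proof of the Surya--Warnke conjecture.

\begin{theorem}\label{thm:SW}
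If $\mu_*\ll\mu=O(n/r^2)$, then $\Var(\chi)=\Theta(\sigma^2)$, and
\[
\Prob(\chi\in I)\le O\big(|I|/\sigma\big)+o(1)
\]
uniformly over all intervals $I$, where $|I|$ denotes length.
\end{theorem}

For larger $\mu$ we can still determine the exponent of the fluctuations.

\begin{theorem}\label{thm:gap}
Let $\mu\ge n/r^2$. Suppose either that $\mu\ll (n\log n)/r^2$, or that $p\to1$ and $\mu\le e^{(1-\eps)r}n$. Then $\Var(\chi)=n^{1+o(1)}$, and $\Prob(\chi\in I)=o(1)$ uniformly over all intervals $I$ of length $n^{1/2-\eps}$.
\end{theorem}

All three theorems rest on a description of an optimal colouring. Let $G\sim G(n,q)$ be the complement of $G(n,p)$, so that colour classes are cliques of $G$. A \emph{$K_t$-matching} is a family of disjoint $t$-cliques. List the $K_{r+1}$-matchings of $K_n$ in a fixed order of non-increasing size, and let $M(G)$ be the first one contained in $G$. Write $s=s(G)$ for its number of cliques and $S$ for its vertex set. A \emph{near-factor} of a graph is a partition of its vertex set into $r$-cliques and at most one smaller clique.

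\begin{theorem}\label{thm:structure}
Under the hypotheses of Theorem~\ref{thm:SW} or Theorem~\ref{thm:gap}, the graph $G-S$ has a near-factor with probability at least $1-n^{-5}$, for all large $n$.
\end{theorem}

In the range of Theorem~\ref{thm:LLT} we have $\mu_{r+2}=o(1)$, and it follows that with high probability
\begin{equation}\label{eq:formula}
\chi(G(n,p))=\Big\lceil\frac{n-s(G)}{r}\Big\rceil .
\end{equation}
This colouring was proposed as a heuristic in~\cite{SW}. For $r=2$ and $\mu\ll n$, the existence of the near-factor is the structure theorem of~\cite{Y24}. For fixed $r\ge3$ and $\mu\ll n$, it is shown in~\cite{Y26} that all but $o(\sqrt\mu)$ vertices of the remainder can be covered. That result holds for every maximal matching at once, whereas ours concerns only $M(G)$.

Section~\ref{sec:overview} outlines the proofs and collects some basic estimates. Section~\ref{sec:new} contains the main counting lemma, from which we deduce Theorem~\ref{thm:structure} in Section~\ref{sec:factor}. We prove Theorem~\ref{thm:LLT} in Section~\ref{sec:LLT}, and Theorems~\ref{thm:SW} and~\ref{thm:gap} in Section~\ref{sec:conc}. Section~\ref{sec:further} describes what remains open.

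\section{Proof overview}\label{sec:overview}

\subsection{Finding a near-factor}

There are two obstacles to Theorem~\ref{thm:structure}. The factor theorem of Johansson, Kahn and Vu~\cite{JKV} and its refinement in~\cite{Y26} concern fixed $r$, and $G-S$ is not a binomial random graph. We deal with both by showing that, \emph{conditionally on $M(G)$}, the $r$-cliques of $G-S$ contain a binomial random hypergraph, up to a very small error probability.

For this we adapt the coupling that Riordan~\cite{Ri} introduced for fixed $r$ in the unconditioned graph (see also~\cite{Htri}). One tests randomly selected $r$-sets one at a time, and uses Harris's inequality to bound from below the chance that each test succeeds. The event $M(G)=M$ says that the edges of $M$ are present and that a decreasing event holds, which is the same kind of information as the tests produce. The work lies in showing that a successful test is unlikely to create any other relevant clique, even when $r$ has order $\log n$ and each vertex already lies in polynomially many accepted sets. This is Lemma~\ref{lem:Q}.

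We then find a perfect matching in the random hypergraph by the spread method of Alweiss, Lovett, Wu and Zhang~\cite{ALWZ} and Frankston, Kahn, Narayanan and Park~\cite{FKNP}, whose constants do not depend on $r$. We use the following form, due to Rao~\cite{Rao} and Tao, as stated in~\cite[Theorem~3]{BCW}.

\begin{lemma}[Spread lemma]\label{lem:spread}
There is an absolute constant $C_0$ with the following property. Let $\ell\ge2$, let $0<\pi,x\le1/2$, and let $\kappa\ge C_0\pi^{-1}\log(\ell/x)$. Let $\mathcal S$ be a family of at least $\kappa^\ell$ subsets of size $\ell$ of a finite set, such that each non-empty set $J$ lies in at most $\kappa^{\ell-|J|}$ members of $\mathcal S$. Then a random set that contains each element independently with probability $\pi$ contains a member of $\mathcal S$ with probability greater than $1-x$.
\end{lemma}

\subsection{Concentration of clique-matchings in $G(n,q)$}

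By~\eqref{eq:formula}, it remains to understand $s$. Let $X_t$ be the number of $t$-cliques in $G$, and put $X=X_{r+1}$. For $0\le j\le n/(r+1)$ let
\[
\beta_j=\binom{n-(r+1)j}{r+1}\Big/\binom n{r+1},
\]
and let $\beta=\E[\beta_s]$, the probability that a uniformly random $(r+1)$-set misses $S$.

\begin{theorem}\label{thm:matching}
If $1\le\mu\le n^{1+o(1)}$, then
\begin{itemize}
\item[(a)] $(1-o(1))\beta^2\mu\le\Var(s)\le(1+o(1))\mu$;
\item[(b)] $\Var(X-s)\le(1-\beta+o(1))\mu$;
\item[(c)] $\beta_j\,\Prob(s=j)\le\mu^{-1}\Cov\big(X,\one[s>j]\big)\le\mu^{-1/2}$ for every $j$, if $n$ is large.
\end{itemize}
\end{theorem}

The idea of deducing a central limit theorem from $\Var(X-s)=o(\mu)$ is Yan's~\cite{Y26}; he proves this bound for fixed $r$ using the Efron--Stein inequality. We instead plant one random clique, as in~\cite{HR,Y24}, and use the fact that $s$ and $X-s$ are both increasing. This argument is uniform in $r$. It also gives (c), which yields both the local limit and non-concentration for every $n$.

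\subsection{Basic estimates}

From now on $n$ is large and $\mu\ge1$. Note that
\begin{equation}\label{eq:mubounds}
\big(nq^{r/2}/(r+1)\big)^{r+1}\le\mu\le\big(nq^{r/2}\big)^{r+1}.
\end{equation}
Since $q\le e^{-2}-\eps$, it follows that there is a constant $0<c<1/4$, depending only on $\eps$, such that
\begin{equation}\label{eq:c}
q^{r/2}\ge1/n\qquad\text{and}\qquad e^r\le n^{1-3c}.
\end{equation}
Similarly, $r=o(\log n)$ if $p\to1$. Hence $\mu\le n^{1+o(1)}$ in all of our theorems, and we assume this as well. By~\eqref{eq:mubounds},
\begin{equation}\label{eq:q}
q\le n^{-2/(r+1)+o(1)}\ \text{ if $r$ is constant},\qquad q^r=n^{-2+o(1)}\ \text{ if } r\to\infty .
\end{equation}
For $1\le j\le t$, define
\[
f_t(j)=\frac{n^{t-j}}{(t-j)!}\,q^{\binom t2-\binom j2}\qquad\text{and}\qquad h_t(j)=\min\{j-1,\,t-j\}.
\]
Thus $f_t(j)$ bounds the expected number of $t$-cliques that extend a given $j$-clique. Put
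\[
\lambda=f_{r+1}(1)=(1+o(1))(r+1)\mu/n\le n^{o(1)}.
\]
For $2\le j\le t-1$ we have $h_t(j)\ge1$ and, since $(j-1)+(t-j)=t-1\ge2t/3$,
\begin{equation}\label{eq:h}
\frac{(j-1)(t-j)}t\ge\frac{h_t(j)}3\qquad\text{and}\qquad\binom tj\le t^{2h_t(j)}.
\end{equation}
The following calculation is carried out in the Appendix.

\begin{lemma}\label{lem:basic}
We have $f_r(1)\ge\mu^{(r-1)/(r+1)}$ and $\mu_{r+2}\le\lambda^{(r+2)/r}$. Moreover, for $t\in\{r+1,r+2\}$,
\[
f_t(j)\le n^{-h_t(j)/4}\quad(2\le j\le t)\qquad\text{and}\qquad\Var(X_t)\le(1+o(1))\mu_t .
\]
\end{lemma}

We use the inequalities of Chernoff, Azuma and Harris in their standard forms (see~\cite{JLR}). The last of these says that two increasing functions of independent random variables have non-negative covariance.

\section{Bounding the number of new cliques}\label{sec:new}

It suffices to prove Theorem~\ref{thm:structure} along subsequences on which $r$ is constant or $r\to\infty$, so we assume in this section and the next that one of these holds. Fix $\gamma=\gamma(n)\in(0,1]$ such that
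\begin{equation}\label{eq:gamma}
\gamma^r=n^{-o(1)}\qquad\text{and}\qquad\gamma^rf_r(1)\gg e^r\log n .
\end{equation}
In Lemma~\ref{lem:gamma} we will choose $\gamma$ so that $G-S$ is very likely to have at least $\gamma n$ vertices. Let $\omega_0\le\log n$ tend to infinity, and set
\[
\Delta=\omega_0\gamma^{-r}e^r\log n,\qquad D=10r\Delta,\qquad \pi=\frac{(r-1)!\,\Delta}{n^{r-1}},\qquad\delta=\frac{2\pi}{q^{\binom r2}}=\frac{2\Delta}{f_r(1)}.
\]
By~\eqref{eq:gamma} we may choose $\omega_0$ so that $\delta=o(1)$. By~\eqref{eq:c},
\begin{equation}\label{eq:D}
\log n\le\Delta\le D\le n^{1-2c},\qquad\text{and}\qquad D=n^{o(1)}\ \text{ if $r$ is constant}.
\end{equation}

Fix a $K_{r+1}$-matching $M$ of $K_n$ whose set $U$ of uncovered vertices has size at least $\gamma n$. All estimates will be uniform in $M$. If $r\to\infty$, let $\cA$ be the family of all $r$-subsets of $U$. If $r$ is constant, split $U$ into $r$ parts as equally as possible, and let $\cA$ consist of the sets with one vertex in each part. Let $\cA_\pi$ contain each member of $\cA$ independently with probability $\pi$.

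For a family of sets $\cB$, let $R(\cB)$ be the graph on $V(G)$ whose edges are the pairs contained in a member of $\cB$. For a set $W$ of vertices, let
\[
Y_\cB(W)=\sum_{B\in\cB}\max\{|B\cap W|-1,\,0\}.
\]
Finally, put $L=11/c$.

\begin{definition}\label{def:sparse}
A family $H\subset\cA$ is \emph{sparse} if $\cB=M\cup H$ and $R=R(\cB)$ satisfy the following.
\begin{itemize}
\item[(i)] Each vertex lies in at most $10\Delta$ members of $\cB$.
\item[(ii)] If $B\in\cB$ and $v\notin B$, then $v$ has at most $L$ $R$-neighbours in $B$.
\item[(iii)] $Y_\cB(W)\le L|W|$ whenever $|W|\le r+1$.
\item[(iv)] If $r$ is constant, then any two vertices have at most $(r+1)L$ common $R$-neighbours.
\end{itemize}
\end{definition}

Subfamilies of sparse families are sparse. By (i), the graph $R$ has maximum degree at most $D$, and $|\cB|\le n^{2-2c}$. We prove the next lemma in the Appendix.

\begin{lemma}\label{lem:sparse}
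$\cA_\pi$ is sparse with probability $1-O(n^{-8})$.
\end{lemma}

Let $F\subset\cA$ and $A\in\cA\setminus F$. In the application, $F$ is the family of sets accepted so far and $A$ is the next set to be tested. Let $\cT(F,A)$ be the family of vertex sets $T\ne A$ of size $r$ or $r+1$ such that some pair in $T\cap A$ is not an edge of $R(F)$. Put
\[
\cB=M\cup F\cup\{A\}\qquad\text{and}\qquad R=R(\cB),
\]
and let $\bar e(T)$ be the number of pairs in $T$ that are not edges of $R$. With the weights $w_r=\delta$ and $w_{r+1}=1$, define
\[
Q(F,A)=\sum_{T\in\cT(F,A)}w_{|T|}\,q^{\bar e(T)} .
\]
The purpose of this section is to prove the following deterministic bound.

\begin{lemma}\label{lem:Q}
If $F\cup\{A\}$ is sparse, then $Q(F,A)\le1/2$.
\end{lemma}

Assume for the rest of the section that $F\cup\{A\}$ is sparse. We first record a weighted version of Lemma~\ref{lem:basic}. Write $g_t(j)=w_tf_t(j)$.

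\begin{observation}\label{obs:g}
If $t\in\{r,r+1\}$ and $2\le j\le t$, then $g_t(j)\le n^{-c\,h_t(j)/2}$.
\end{observation}

\begin{proof}
This is trivial if $j=t$, and follows from Lemma~\ref{lem:basic} if $t=r+1$. So let $t=r$ and $2\le j\le r-1$. By~\eqref{eq:c},
\[
g_r(j)=2\Delta\,\frac{f_r(j)}{f_r(1)}\le2\Delta\Big(\frac rn\Big)^{j-1}q^{-\binom j2}\le2\Delta\big(rn^{-(r-j)/r}\big)^{j-1}.
\]
If $r$ is constant, this is at most $n^{-h_r(j)/3+o(1)}$, by~\eqref{eq:h} and~\eqref{eq:D}. If $r\to\infty$ and $j\le cr$, it is at most $2n^{1-2c}(rn^{c-1})^{j-1}\le 2(rn^{-c})^{j-1}$. If $r\to\infty$ and $j>cr$, we use~\eqref{eq:q} instead to get
\[
g_r(j)\le\big(nq^{(r+j-1)/2}\big)^{r-j}\le n^{-(c-o(1))(r-j)}.\qedhere
\]
\end{proof}

When $r$ is constant, it is enough to count components, as in~\cite{Ri}.

\begin{proof}[Proof of Lemma~\ref{lem:Q} when $r$ is constant]
Consider the sets $T\in\cT(F,A)$ of size $t$ for which $R[T]$ has $k+1$ components. One component contains $T\cap A$, so $k\le t-2$. There are at most $n^{k+o(1)}$ such sets, since $D=n^{o(1)}$, and each has $\bar e(T)\ge\binom t2-\binom{t-k}2$. If $k\ge1$, they contribute at most $n^{o(1)}g_t(t-k)=o(1)$, by Observation~\ref{obs:g}. The sets with $k=0$ and $\bar e(T)\ge1$ contribute at most $n^{o(1)}q=o(1)$, by~\eqref{eq:q}.

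If $\bar e(T)=0$, then $T\subset U$, since $T$ meets $A$ and no edge of $R$ leaves $U$. As $R[U]$ is $r$-partite, we have $|T|=r$. So $T$ consists of two vertices of $A$ and $r-2$ of their common neighbours. By (iv) there are $O(1)$ such sets, and they contribute $O(\delta)=o(1)$.
\end{proof}

Now suppose that $r\to\infty$. Here $D$ may be a power of $n$ while $q$ is constant, so a single missing pair no longer pays for anything. We separate the members of $\cB$ that have a large intersection with $T$ from the rest. Put $\eta=c/(4L)$. Given $T\in\cT(F,A)$, call $B\in\cB\setminus\{A\}$ \emph{heavy} if $|B\cap T|\ge\eta r$. By (iii), there are at most $k_0=2L/\eta$ heavy sets. The \emph{core} of $T$ is
\[
C=(A\cap T)\cup\bigcup_{B\text{ heavy}}(B\cap T).
\]
The next lemma says that the edges of $R[T]$ outside the core cost only a factor of two.

\begin{lemma}\label{lem:core}
The sets $T\in\cT(F,A)$ of size $t$ with a given core $C$ contribute at most $2g_t(|C|)\,q^{\bar e(C)}$ to $Q(F,A)$.
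\end{lemma}

\begin{proof}
Put $u=t-|C|$, and define $y\ge0$ so that exactly $u-y$ components of $R[T]$ miss $C$. We can build $T$ from $C$ by adding a set of $u-y$ roots, one in each of these components, and then $y$ further vertices in turn, each adjacent in $R$ to a vertex already present. Given $y$, the number of choices for $T$ is therefore at most
\[
\frac{n^{u-y}}{(u-y)!}\,(tD)^y\le\frac{n^u}{u!}\Big(\frac{t^2D}n\Big)^y .
\]

Let $W$ be the set of vertices of $T\setminus C$ that are not isolated in $R[T]$. The component of each root in $W$ contains one of the $y$ further vertices, so $|W|\le2y$. A vertex of $W$ lies neither in $A$ nor in a heavy set, so by (ii) it has at most $(k_0+1)L$ neighbours in $C$. For the same reason $|B\cap W|<\eta r$ for every $B\in\cB$, and so by (iii),
\[
e(R[W])\le\sum_{B\in\cB}\binom{|B\cap W|}2\le\frac{\eta r}2\,Y_\cB(W)\le\eta Lry .
\]
Since $r\to\infty$, at most $2\eta Lry=cry/2$ edges of $R[T]$ are not contained in $C$. Hence
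\[
\bar e(T)\ge\bar e(C)+\binom t2-\binom{|C|}2-\frac{cry}2 .
\]
Now $q^{-cr/2}\le n^c$ by~\eqref{eq:c}, so the total contribution is at most
\[
g_t(|C|)\,q^{\bar e(C)}\sum_{y\ge0}\big(t^2Dn^{c-1}\big)^y .
\]
By~\eqref{eq:D}, the sum is at most $2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:Q} when $r\to\infty$]
Fix $t\in\{r,r+1\}$. We sum the bound of Lemma~\ref{lem:core} over the possible cores, according to the number of heavy sets.

\emph{No heavy set.} Here $C=T\cap A$ has size $j$ with $2\le j\le t-1$, because $T\not\subset A$. There are at most $\binom tj$ choices for $C$, so by~\eqref{eq:h} and Observation~\ref{obs:g} the total is at most
\[
2\sum_{j=2}^{t-1}\big(t^2n^{-c/2}\big)^{h_t(j)}=o(1).
\]

\emph{At least two heavy sets.} The core is the union of a subset of $A$ and subsets of at most $k_0$ other members of $\cB$. As $2^r\le n$, there are $n^{O(1)}$ choices. Let $B$ and $B'$ be distinct heavy sets. If they intersect, then both belong to $F$, and (ii) applied to a vertex of $B'\setminus B$ gives $|B\cap B'|\le L$. By (ii) again, each vertex of $(B'\cap T)\setminus B$ has at least $\eta r-L$ non-neighbours in $B\cap T$. So $\bar e(C)\ge(\eta r-L)^2$, and $q^{\bar e(C)}\le n^{-\Omega(r)}$ by~\eqref{eq:q}. Since $g_t(|C|)\le1$, the total is $o(1)$.

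\emph{Exactly one heavy set $B$.} Put
\[
j=|B\cap T|\ge\eta r,\qquad a=|(A\cap T)\setminus B|,\qquad u=t-j-a .
\]
We have $a\ge1$, since $A\cap T$ lies in $U$ and contains a pair that no member of $F$ covers. Also $|B|-j\le a+u+1$, so given $B$, $a$ and $u$ there are at most $(r+1)^{3(a+u)}$ choices for $C$. By (ii) we have $\bar e(C)\ge a(j-L)$, and $q^{j-L}=n^{-2j/r+o(1)}$ by~\eqref{eq:q}. Moreover $h_t(|C|)=\min\{j+a-1,u\}\ge\eta u$. By Observation~\ref{obs:g}, the triple $(B,a,u)$ therefore contributes at most
\[
2\big(n^{-2j/r+o(1)}\big)^a\big(n^{-c\eta/2+o(1)}\big)^u,
\]
where the $o(1)$ terms are uniform. If $a+u\ge cr/2$, this is $n^{-\Omega(r)}$, because $j/r\ge\eta$. Otherwise $j\ge(1-c/2)r$, and the sum over these $a\ge1$ and $u\ge0$ is at most $n^{-2+c+o(1)}$. There are at most $n^{2-2c}$ choices for $B$, so once more the total is $o(1)$.
\end{proof}

\section{Finding a near-factor in $G-S$}\label{sec:factor}

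We keep the notation of Section~\ref{sec:new}, and write $\Prob_M$ for probability conditioned on $M(G)=M$. Theorem~\ref{thm:structure} will follow from a conditional statement.

\begin{theorem}\label{thm:conditional}
$\Prob_M\big(G[U]\text{ has a near-factor}\big)\ge1-O(n^{-8})$.
\end{theorem}

We begin with the coupling.

\begin{lemma}\label{lem:coupling}
Using additional randomness, one can choose a family $H^*\subset\cA$ of cliques of $G$ such that $\Prob_M(H^*=H)\ge\Prob(\cA_\pi=H)$ for every sparse $H\subset\cA$.
\end{lemma}

\begin{proof}
Write $\cA=\{A_1,\dots,A_N\}$, and let $\xi_1,\dots,\xi_N$ be uniform on $[0,1]$, independent of each other and of $G$. We define random families $\emptyset=F_0\subset\dots\subset F_N=H^*$ inductively. For each value $F$ that $F_{i-1}$ takes with positive probability, put
\[
\rho_i(F)=\Prob_M\big(A_i\text{ is a clique of }G\mid F_{i-1}=F\big),\qquad\delta_i(F)=\min\{\delta,\,\pi/\rho_i(F)\},
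\]
where $\pi/0=\infty$. We \emph{accept} $A_i$, and set $F_i=F_{i-1}\cup\{A_i\}$, if $A_i$ is a clique of $G$ and $\xi_i\le\delta_i(F_{i-1})$. Otherwise we set $F_i=F_{i-1}$. We claim that
\begin{equation}\label{eq:rho}
\rho_i(F)\ge q^{\binom r2}\big(1-Q(F,A_i)\big).
\end{equation}

To see this, fix $i$ and $F$, and for $j<i$ put $d_j=\delta_j(F\cap\{A_1,\dots,A_{j-1}\})\le\delta$. The event $\{M(G)=M,\ F_{i-1}=F\}$ is the intersection of two events. The first is that $R(M\cup F)\subset G$ and $\xi_j\le d_j$ for all $A_j\in F$. Conditioning on it gives a product measure $\Prob'$. The second, which we call $\cD$, is that
\begin{itemize}
\item $G$ contains no $K_{r+1}$-matching that precedes $M$ in our list, and
\item there is no $j<i$ such that $A_j\notin F$, $\xi_j\le d_j$ and $A_j$ is a clique of $G$.
\end{itemize}

Let $Z$ be the set of pairs in $A_i$ that are not edges of $R(F)$. Let $\cD^-\supset\cD$ be the event that the two conditions above hold with $G\setminus Z$ in place of $G$. Call $T\in\cT(F,A_i)$ \emph{marked} if $|T|=r+1$, or if $T=A_j$ for some $j$ with $\xi_j\le\delta$. Let $\cE$ be the event that no marked set is a clique of $G\cup Z$. No member of $F$ belongs to $\cT(F,A_i)$, so the union bound gives $\Prob'(\cE)\ge1-Q(F,A_i)$.

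If $\cD^-$ holds and $\cD$ fails, then some pair of $Z$ lies in an $(r+1)$-clique of $G$, or in a clique $A_j$ with $j<i$ and $\xi_j\le\delta$. In both cases $\cE$ fails. Thus $\cD^-\cap\cE\subset\cD$. The events $\cD^-$ and $\cE$ do not depend on the pairs in $Z$, and both are decreasing in the edges of $G$ and in the variables $-\xi_j$. By Harris's inequality,
\[
\Prob'\big(\{Z\subset G\}\cap\cD\big)\ge q^{|Z|}\,\Prob'(\cD^-\cap\cE)\ge q^{\binom r2}\,\Prob'(\cD)\,\Prob'(\cE).
\]
Dividing by $\Prob'(\cD)$ proves~\eqref{eq:rho}.

Given $F_{i-1}=F$, the set $A_i$ is accepted with probability $\delta_i(F)\rho_i(F)\le\pi$. If $F\cup\{A_i\}$ is sparse, then $\rho_i(F)\ge q^{\binom r2}/2=\pi/\delta$ by~\eqref{eq:rho} and Lemma~\ref{lem:Q}, so this probability equals $\pi$. Multiplying over $i$, we obtain $\Prob_M(H^*=H)\ge\pi^{|H|}(1-\pi)^{N-|H|}$ for every sparse $H$.
\end{proof}

Write $|U|=r\ell+m$ with $0\le m<r$. Say that $H\subset\cA$ \emph{tiles} $U$ if $U$ is the disjoint union of $\ell$ members of $H$ and an $m$-subset of a member of $H$.

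\begin{lemma}\label{lem:tiles}
$\cA_\pi$ tiles $U$ with probability $1-O(n^{-8})$.
\end{lemma}

\begin{proof}
Let $U'\subset U$ have size $r\ell$, with $\ell$ vertices in each part if $r$ is constant. We first show that $\cA_\pi$ contains a perfect matching of $U'$ with probability at least $1-n^{-10}$. The number of perfect matchings of $U'$ in $\cA$ is $\Phi_\ell$, where
\[
\Phi_i=\prod_{k=1}^i\binom{kr-1}{r-1}=\frac{(ri)!}{i!\,r!^i}\ \text{ if } r\to\infty,\qquad\Phi_i=\prod_{k=1}^ik^{r-1}\ \text{ if $r$ is constant}.
\]
Put $\kappa=\Phi_\ell^{1/\ell}$. The factors in these products increase with $k$, so any $j\le\ell$ members of $\cA$ lie in at most $\Phi_{\ell-j}\le\kappa^{\ell-j}$ perfect matchings. Since $k!/(k/e)^k$ is increasing, we have $\kappa\ge(r\ell/e)^{r-1}/(r-1)!$ in the first case and $\kappa\ge(\ell/e)^{r-1}$ in the second. As $r\ell\ge\gamma n-r$ and $r^2=o(\gamma n)$, in both cases
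\[
\pi\kappa=\Omega\big(\Delta(\gamma/e)^{r-1}\big)\gg\log n .
\]
So Lemma~\ref{lem:spread} applies with $x=n^{-10}$.

This proves the lemma if $m=0$. Otherwise, choose an $m$-subset $A'$ of each $A\in\cA$; if $r$ is constant, take the vertices of $A$ in the $m$ larger parts. The event that $\cA_\pi$ contains no perfect matching of $U\setminus A'$ has probability at most $n^{-10}$, and is independent of the event $A\in\cA_\pi$. The expected number of $A$ for which both occur is at most $\pi|\cA|n^{-10}\le n^{-8}$. Finally, $\Prob(\cA_\pi=\emptyset)\le n^{-10}$ by the first paragraph.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conditional}]
If $H^*$ tiles $U$, then $G[U]$ has a near-factor. Sum the inequality of Lemma~\ref{lem:coupling} over all sparse $H$ that tile $U$, and apply Lemmas~\ref{lem:sparse} and~\ref{lem:tiles}.
\end{proof}

It remains to choose $\gamma$.

\begin{lemma}\label{lem:gamma}
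Under the hypotheses of Theorem~\ref{thm:SW} or Theorem~\ref{thm:gap}, there is a $\gamma$ satisfying~\eqref{eq:gamma} such that $\Prob(n-|S|<\gamma n)=n^{-\omega(1)}$. In the case of Theorem~\ref{thm:SW} we may take $\gamma^r=\Omega(1)$.
\end{lemma}

\begin{proof}
Suppose first that $\mu\ll(n\log n)/r^2$, so that $r\lambda=o(\log n)$, and take $\gamma=(1-1/r)e^{-2\lambda}$. Then $\gamma^r\ge e^{-2r\lambda}/4$, which is $n^{-o(1)}$, and is $\Omega(1)$ if $\mu=O(n/r^2)$. By Harris's inequality, a given vertex lies in no $(r+1)$-clique with probability at least
\[
\Big(1-q^{\binom{r+1}2}\Big)^{\binom{n-1}r}\ge e^{-2\lambda},
\]
so $\E[n-|S|]\ge e^{-2\lambda}n$. Changing the edges at one vertex changes $s$ by at most one. By Azuma's inequality, $n-|S|\ge e^{-2\lambda}n-(r+1)\sqrt n\log n\ge\gamma n$ with probability $1-n^{-\omega(1)}$.

In the remaining case $p\to1$ and $\mu\le e^{(1-\eps)r}n$, and we may assume that $r\to\infty$. Let $\gamma<1/2$ be a small constant, so that $\gamma^r=n^{-o(1)}$. Put $t=r+1$ and $k=\lceil(1-\gamma)n/t\rceil$. The expected number of $K_t$-matchings of size $k$ is at most
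\begin{equation}\label{eq:first}
\frac{(2\mu)^k}{k!}\prod_{i<tk}\Big(1-\frac in\Big)\le\exp\bigg(\Big(1-\eps+\int_0^{1-\gamma}\log(1-x)\,dx+o(1)\Big)n\bigg),
\end{equation}
since $(2\mu)^k/k!\le(4et\,e^{(1-\eps)r})^k$. The integral tends to $-1$ as $\gamma\to0$, so this is $e^{-\Omega(n)}$ if $\gamma$ is small enough.

Finally we check the second condition in~\eqref{eq:gamma}, using $f_r(1)\ge\mu^{(r-1)/(r+1)}$. In Theorem~\ref{thm:SW}, the assumption $\mu\gg\mu_*$ gives $f_r(1)\gg e^{r-2}\log n$, and $\gamma^r=\Omega(1)$. In Theorem~\ref{thm:gap} we have $f_r(1)\ge n^{(r-1)/(r+1)-o(1)}$. This is at least $n^ce^r$, because $c<1/4$ if $r$ is constant, and by~\eqref{eq:c} if $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Take $\gamma$ from Lemma~\ref{lem:gamma}, and apply Theorem~\ref{thm:conditional} to each value of $M(G)$ that leaves at least $\gamma n$ vertices uncovered.
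\end{proof}

We can now compare $\chi$ with $s$. Put $\zeta=\chi-(n-s)/r$.

\begin{corollary}\label{cor:zeta}
We have $\E[\zeta^2]=O(1)$ under the hypotheses of Theorem~\ref{thm:SW}, and $\E[\zeta^2]\le n^{o(1)}$ under those of Theorem~\ref{thm:gap}. Under those of Theorem~\ref{thm:LLT}, \eqref{eq:formula} holds with high probability.
\end{corollary}

\begin{proof}
In any partition of $G$ into cliques, at most $s$ parts have more than $r$ vertices, and a part of size $r+1+i$ contains at least $i$ cliques of size $r+2$. Hence $n\le r\chi+s+X_{r+2}$. If $G-S$ has a near-factor, then
\[
\chi\le s+\Big\lceil\frac{n-(r+1)s}r\Big\rceil=\Big\lceil\frac{n-s}r\Big\rceil .
\]
So $-X_{r+2}\le\zeta<1$ with probability at least $1-n^{-5}$, and $|\zeta|\le n$ always. By Lemma~\ref{lem:basic}, $\E[\zeta^2]=O(1+\mu_{r+2}^2)=O(1+\lambda^4)$, which gives the first two claims. In Theorem~\ref{thm:LLT} we have $\lambda=o(1)$, so $X_{r+2}=0$ with high probability, and~\eqref{eq:formula} follows.
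\end{proof}

\section{A Local Limit Theorem: Proof of Theorem~\ref{thm:LLT}}\label{sec:LLT}

We first prove the estimates for $s$ stated in Section~\ref{sec:overview}.

\begin{proof}[Proof of Theorem~\ref{thm:matching}]
Let $G^+$ be obtained from $G$ by adding all pairs inside an independent, uniformly random $(r+1)$-set $T$. Given $T$, the graph $G^+$ has the law of $G$ conditioned on $T$ being a clique. Averaging over $T$ gives $\E[\psi(G^+)]=\E[X\psi(G)]/\mu$ for every function $\psi$, that is,
\begin{equation}\label{eq:plant}
\Cov\big(X,\psi(G)\big)=\mu\,\E\big[\psi(G^+)-\psi(G)\big].
\end{equation}
Always $s(G^+)\ge s(G)$, and the inequality is strict if $T$ misses $S$. Taking $\psi=\one[s>j]$ gives the first inequality in (c). The second follows from the Cauchy--Schwarz inequality, since $\Var(X)\le(1+o(1))\mu$ by Lemma~\ref{lem:basic}, and an indicator has variance at most $1/4$.

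Taking $\psi=s$ in~\eqref{eq:plant} gives $\Cov(X,s)\ge\beta\mu$. Adding one edge to a graph raises $s$ by at most one, and does so only if it creates an $(r+1)$-clique. Hence $s$ and $X-s$ are both increasing, and $\Cov(s,X-s)\ge0$ by Harris's inequality. It follows that
\[
\Var(s)\le\Var(X)\qquad\text{and}\qquad\Var(X-s)\le\Cov(X,X-s)\le\Var(X)-\beta\mu .
\]
Finally, $\Var(s)\ge\Cov(X,s)^2/\Var(X)$. These three inequalities give (a) and (b).
\end{proof}

For the rest of the section, suppose that $\mu_*\ll\mu\ll n/r^2$. Then $\sigma\to\infty$. Since $\beta_j\ge1-(r+1)^2j/n$ and $\E[s]\le\mu$, we have $\beta=1-o(1)$, and hence
\begin{equation}\label{eq:vars}
\Var(s)=(1+o(1))\mu\qquad\text{and}\qquad\Var(X-s)=o(\mu).
\end{equation}

\begin{lemma}\label{lem:local}
Put $x_j=(j-\E s)/\sqrt\mu$. For each fixed $K$, uniformly over integers $j$ with $|x_j|\le K$,
\[
\Prob(s=j)\le\frac{\phi(x_j)+o(1)}{\sqrt\mu}.
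\]
\end{lemma}

\begin{proof}
We use the Stein--Chen bound for positively related indicators (see~\cite{BHJ} or~\cite[Section~6.2]{JLR}). It says that if $Y$ is a sum of indicators of increasing events in a product space, each of probability at most $x$, then the total variation distance between $Y$ and a Poisson variable of the same mean is at most $\Var(Y)/\E[Y]-1+2x$. For $Y=X$ this is $o(1)$, by Lemma~\ref{lem:basic}. Since $\mu\to\infty$, it follows that $(X-\mu)/\sqrt\mu$ converges in distribution to $\mathcal N(0,1)$. By~\eqref{eq:vars}, so does $s^*=(s-\E s)/\sqrt\mu$.

The second moment of $s^*$ is bounded, so by uniform integrability
\[
\E\big[s^*\one[s^*>x]\big]\longrightarrow\int_x^\infty z\phi(z)\,dz=\phi(x),
\]
uniformly for $|x|\le K$. We may assume that $j\ge0$. By Theorem~\ref{thm:matching}(c) and~\eqref{eq:vars},
\[
\beta_j\,\Prob(s=j)\le\frac{\Cov\big(s,\one[s>j]\big)+o(\sqrt\mu)}{\mu}=\frac{\phi(x_j)+o(1)}{\sqrt\mu}.
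\]
Since $j\le2\mu$, we have $\beta_j=1-o(1)$.
\end{proof}

An upper bound on the point probabilities is enough, because they sum to one.

\begin{proof}[Proof of Theorem~\ref{thm:LLT}]
By Corollary~\ref{cor:zeta} and~\eqref{eq:vars}, we have $\E\chi=(n-\E s)/r+O(1)$ and $\Var(\chi)=(1+o(1))\sigma^2$. By~\eqref{eq:formula}, it suffices to show that $\sum_k|a_k-b_k|\to0$, where
\[
a_k=\Prob\Big(\Big\lceil\frac{n-s}r\Big\rceil=k\Big),\qquad b_k=\frac{\phi(y_k)}\sigma,\qquad y_k=\frac{k-\E\chi}\sigma .
\]
Now $a_k$ is the sum of $\Prob(s=j)$ over the $r$ integers $n-rk\le j<n-rk+r$, each of which has $x_j=-y_k+O(1/\sigma)$. For fixed $K$, Lemma~\ref{lem:local} therefore gives $a_k\le b_k+o(1/\sigma)$ uniformly for $|y_k|\le K$. By Chebyshev's inequality, the $a_k$ with $|y_k|>K$ sum to $O(K^{-2})$. Since $\sum_ka_k=1$ and $\sum_kb_k=1+o(1)$,
\[
\sum_k|a_k-b_k|=2\sum_k\max\{a_k-b_k,0\}+o(1)\le O(K^{-2})+o(1).
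\]
As $K$ was arbitrary, the theorem follows.
\end{proof}

\section{Non-concentration: Proof of Theorems~\ref{thm:SW} and~\ref{thm:gap}}\label{sec:conc}

We prove both theorems at once. Take $\gamma$ from Lemma~\ref{lem:gamma}, and put $\alpha=\gamma^{r+1}/2$. By that lemma and Corollary~\ref{cor:zeta}, we have
\begin{align}
\alpha&=\Omega(1),&\E[\zeta^2]&=O(1),&\sigma&\to\infty&&\text{in Theorem~\ref{thm:SW}},\label{eq:case1}\\
\alpha&=n^{-o(1)},&\E[\zeta^2]&\le n^{o(1)},&\sigma&=n^{1/2+o(1)}&&\text{in Theorem~\ref{thm:gap}}.\label{eq:case2}
\end{align}
Call $j\ge0$ \emph{typical} if $n-(r+1)j\ge\gamma n$. Then $s$ is typical with high probability, and $\beta_j\ge\alpha$ for typical $j$, since $r^2=o(\gamma n)$. In particular $\beta\ge(1-o(1))\alpha$, so Theorem~\ref{thm:matching}(a) gives
\[
(1-o(1))\,\alpha\sigma\le\frac{\sqrt{\Var(s)}}r\le(1+o(1))\,\sigma .
\]
The standard deviations of $\chi$ and $s/r$ differ by at most $\E[\zeta^2]^{1/2}=o(\alpha\sigma)$. This proves both statements about the variance.

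Next, Theorem~\ref{thm:matching}(c) gives $\Prob(s=j)\le1/(\alpha\sqrt\mu)$ for typical $j$. If $\chi\in I$ and $|\zeta|\le\sqrt\sigma$, then $s$ lies in a fixed set of at most $r(|I|+2\sqrt\sigma)+1$ integers. Hence
\[
\Prob(\chi\in I)\le\frac{|I|+2\sqrt\sigma+1}{\alpha\sigma}+\frac{\E[\zeta^2]}\sigma+o(1)=\frac{|I|}{\alpha\sigma}+o(1).
\]
By~\eqref{eq:case1} and~\eqref{eq:case2}, this completes both proofs.\qed

\section{Further Discussions}\label{sec:further}

Our results say nothing about $p=1/2$, and for constant $p>1-e^{-2}$ they omit the values $n_t\le n\le en_t$. Both restrictions come from the factor $e^r$ in $\mu_*$, which the structure theorem needs. Indeed, if $r\to\infty$ and $1\le\mu\le e^{(1-\eps)r}$, then $\mu_r=O(n\mu/r)$, and the count~\eqref{eq:first} with $t=r$ shows that with high probability every $K_r$-matching misses $\Omega(n)$ vertices. Since $|S|=o(n)$, the graph $G-S$ then has no near-factor. In this range the heuristic of~\cite{HR} suggests that the number of independent $r$-sets also contributes to the fluctuations.

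When $\mu=\Theta(n/r^2)$, we have found the order of the variance but not the limit law. Here $X$ should no longer approximate $s$ well, and one would need a central limit theorem for the largest clique-matching itself. For ordinary matchings, such a theorem was proved by Glasgow, Kwan, Sah and Sawhney~\cite{GKSS}.

Finally, Theorem~\ref{thm:gap} determines only the exponent. For fixed $r$ and $n\ll\mu\ll n\log n$, Yan~\cite{Y24} suggests that the fluctuations are governed by the number of vertices in no $(r+1)$-clique. Our bounds are consistent with this, but do not prove it.

\appendix

\section{Proofs of Lemmas~\ref{lem:basic} and~\ref{lem:sparse}}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
For $x>0$, the sequence $(x^k/k!)^{1/k}$ decreases in $k$. With $x=nq^{r/2}$ we have $f_r(1)=x^{r-1}/(r-1)!$ and $\mu\le x^{r+1}/(r+1)!$. With $x=nq^{(r+1)/2}$ we have $\lambda=x^r/r!$ and $\mu_{r+2}\le x^{r+2}/(r+2)!$. This gives the first two inequalities.

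Next, let $t\in\{r+1,r+2\}$, and suppose that $f_t(1)\le n^{o(1)}$. Since $f_t(t)=1$, we may take $2\le j\le t-1$. Put $u=t-j$, $h=h_t(j)$ and
\[
\tau=1-\binom j2\Big/\binom t2=\frac{u(t+j-1)}{t(t-1)}\in[0,1].
\]
Then
\[
f_t(j)=f_t(1)^\tau\cdot\frac{(t-1)!^{\,\tau}}{u!}\cdot n^{-u(j-1)/t}.
\]
The middle factor is at most $t^{j-1}$, as $\tau\le1$, and at most $t^{2u}$, as $(t-1)\tau\le2u$. By~\eqref{eq:h},
\[
f_t(j)\le n^{o(1)}\,t^{2h}\,n^{-h/3}\le n^{-h/4}.
\]
Our assumption holds for $t=r+1$ because $\lambda\le n^{o(1)}$. It then holds for $t=r+2$, because $f_{r+2}(1)\le\lambda f_{r+1}(r)\le\lambda$. Finally, $t$-sets that share at most one vertex are cliques independently, so
\[
\Var(X_t)\le\mu_t\sum_{j=2}^t\binom tjf_t(j)\le\mu_t\Big(1+\sum_{j=2}^{t-1}\big(t^2n^{-1/4}\big)^{h_t(j)}\Big)=(1+o(1))\mu_t.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
Let $H=\cA_\pi$. The number of members of $H$ containing a given vertex is binomial with mean at most $\Delta$, so it is at least $10\Delta$ with probability at most $(e/10)^{10\Delta}\le n^{-10}$. This gives (i).

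The other properties follow from one estimate. Fix a set $W$ with $|W|\le n^{c/3}$. The expected number of $B\in H$ with $|B\cap W|=j\ge2$ is at most $|W|^j\Delta(r/n)^{j-1}$. By independence and~\eqref{eq:D},
\[
\E\big[n^{cY_H(W)}\big]\le\exp\Big(\Delta|W|\sum_{j\ge2}\big(r|W|n^{c-1}\big)^{j-1}\Big)\le2,
\]
and therefore
\begin{equation}\label{eq:tail}
\Prob\big(Y_H(W)\ge y\big)\le2n^{-cy}\qquad\text{for all } y\ge0.
\end{equation}

For (iii), note that $Y_M(W)\le|W|$ and $c(L-1)\ge10$. By~\eqref{eq:tail}, the probability of failure is at most $\sum_{k\ge1}2n^{k-10k}=O(n^{-9})$.

For (ii), we may assume that $B\in H$ and $v\in U$, since each member of $M$ is a component of $R$. The number of neighbours of $v$ in $B$ is then at most $Y_{H\setminus\{B\}}(B\cup\{v\})$, which is independent of the event $B\in H$. By~\eqref{eq:tail}, the expected number of pairs $(B,v)$ that violate (ii) is at most $\pi|\cA|\cdot n\cdot2n^{-11}=O(n^{-8})$.

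For (iv), let $r$ be constant. It suffices to consider distinct $u,v\in U$. Let $H'$ consist of the members of $H$ that avoid $u$, and put $W=N_R(u)\cup\{v\}$, which is independent of $H'$. The number of common neighbours of $u$ and $v$ is at most $rY_H(\{u,v\})+Y_{H'}(W)$. If (i) holds, then $|W|\le D+1=n^{o(1)}$. So by~\eqref{eq:tail} and a union bound over $u$ and $v$, the probability that (i) holds and (iv) fails is $O(n^{-9})$.
\end{proof}

\end{document}
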